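\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{On the Memory Needed to Outperform Chebyshev Iteration\\ for Linear Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sketching solvers for linear least squares in $d$ variables remove the dependence of the
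iteration count on the condition number $\kappa$, at the price of storing a $d\times d$
preconditioner. We prove that this price is essentially unavoidable. Consider any randomised
algorithm that reads the rows of the problem $p$ times, performs arbitrary computations and keeps
$o(d^2/p^4)$ bits of memory. We show that its worst-case relative error is at least
\[
 (1-o(1))\,\frac{2\rho^p}{1+\rho^{2p}},\qquad \rho=\frac{\kappa-1}{\kappa+1}.
\]
Chebyshev iteration attains this value while storing a few vectors, so it is minimax optimal in
this class, including the leading constant.

We also show that, with $M\ge d$ bits, accuracy $\epsilon$ requires
$\Omega(\min\{\kappa\log(1/\epsilon),(d^2/M)^{1/3}\})$ passes, and that polynomially many passes
can be needed even to approximate the optimal residual within a constant factor. For sparse
matrices, the memory threshold is the number of non-zeros, up to a power of $p$. The same sharp
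error bound holds for $p$ rounds of distributed computation with $o(d^2/p^2)$ bits of
communication, with no restriction on the form of the messages. The proofs rest on a lower bound
for following a vector through a chain of random rotations, in which partial information is shown
to accumulate only additively along the chain.
\end{abstract}

\section{Introduction and relevant literature}

\subsection{Background}

We study the Linear Least Squares (LLS) problem
\begin{equation}\label{LLS}
 \min_{x\in\R^d}\|Ax-b\|_2^2,
\end{equation}
where $A\in\R^{n\times d}$ has all its singular values in $[1,\kappa]$ and $b\in\R^n$. Its
solution is denoted by $x_*$. When $A$ is large, two basic costs of a solver are the number of
times that it reads the data and the memory that it occupies.

Solvers for \eqref{LLS} fall into two families. Polynomial methods, such as LSQR \cite{PS82} and
Chebyshev iteration \cite{GV61}, store a few vectors and use
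$\mathcal O(\kappa\log(1/\epsilon))$ products with $A$ and $A^T$ to reach accuracy $\epsilon$.
Sketching methods \cite{RT08}, such as Blendenpik \cite{AMT10}, LSRN \cite{MSM14} and the solver
Ski-LLS from Shao's thesis \cite[Chapter 3]{Shao}, factorise a random embedding of $A$ and use the
factor as a preconditioner. They need only $\mathcal O(\log(1/\epsilon))$ iterations, but the
factor has, in general, of order $d^2$ entries.

Many methods aim for the advantages of both families: sparser sketches, incomplete factorisations,
low-rank preconditioners and limited-memory quasi-Newton updates. The benchmarks in \cite{Shao}
compare some of these options and find that the winner depends on the sparsity and conditioning of
$A$. This raises a basic question.
\begin{quote}
\emph{Can any method, by any means, improve on the worst-case convergence of polynomial methods
without storing about $d^2$ bits?}
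\end{quote}
Classical lower bounds do not answer it. They assume that $A$ is accessed through matrix-vector
products, whereas the methods above inspect and recombine the entries of $A$. The following example
shows what a general lower bound has to control.

\begin{example}[A chain of rotations]\label{ex:chain}
Let $y_0\in\R^k$ be a unit vector and let $U_1,U_2$ be $k\times k$ rotations. Consider the system
\[
 x_2-U_2x_1=0,\qquad x_1-U_1x_0=0,\qquad x_0=y_0,
\]
with the equations read in this order. Storing $\mathcal O(k)$ numbers, the obvious method finds
$x_0$, $x_1$ and $x_2$ in the first, second and third pass, respectively. With
$\mathcal O(k^2)$ numbers, one pass is enough. With $\mathcal O(\theta k^2)$ numbers, one can store
the restriction of $U_2$ to a subspace of dimension $\theta k$. After only two passes, one then
knows a component of $x_2$ of squared length about $\theta$.
\end{example}

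Thus spare memory does allow an algorithm to run ahead of the polynomial methods on part of the
solution. Along a chain of length $t$, a loss of even a constant factor per link in the analysis
would limit a lower bound to logarithmically many passes. We show that the gains only add up.

\subsection{Contributions and related work}

\paragraph{Main contributions}
We answer the question in the negative, up to a factor in the memory that is polynomial in the
number of passes. The algorithms considered are restricted only in their memory and in the number
of times that they read the rows. Let $\mathcal E_p(\kappa)$ be the worst-case relative error of
$p$ steps of Chebyshev iteration, given in \eqref{Ep}.
\begin{itemize}
\item With $o(d^2/p^4)$ bits and $p$ passes, no algorithm has worst-case relative error below
$(1-o(1))\mathcal E_p(\kappa)$. This holds both for the error in the solution and for the error in
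the fitted values (Theorem \ref{thm:passes} and Corollary \ref{cor:sharp}). For matrices with
$\mathcal O(k)$ non-zeros per row, the corresponding threshold is $dk/p^3$ bits.
\item With $M\ge d$ bits, $\Omega(\min\{\kappa\log(1/\epsilon),(d^2/M)^{1/3}\})$ passes are
necessary (Corollary \ref{cor:passes}). In particular, for every fixed $\zeta\in(0,1]$, memory
$d^{2-\zeta}$ forces $d^{\Omega(1)}$ passes on polynomially conditioned problems. This remains true
if only a constant-factor approximation of the optimal residual is required (Corollary
\ref{cor:residual}).
\item When the rows are split between two machines, Chebyshev iteration is minimax optimal among
all $p$-round methods that exchange $o(d^2/p^2)$ bits (Theorem \ref{thm:rounds}).
\end{itemize}

\paragraph{Related literature}
The optimality of Chebyshev iteration among deterministic matrix-vector methods is due to
Nemirovsky \cite{Nem92}. Lower bounds for randomised matrix-vector methods were proved by
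Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW20}. Derezi\'nski, Epperly and Meyer
\cite{DEM26} recently obtained the order $\kappa\log(1/\epsilon)$ in that model. One pass in our
model can perform $d^{1-o(1)}$ such products, as well as computations that are not products at all.

For a single pass, quadratic memory lower bounds for regression were proved by Clarkson and
Woodruff \cite{CW09} and by Dagan, Kur and Shamir \cite{DKS19}. The total communication needed for
linear systems and regression is studied in \cite{VWW20,GLP24}. Bounds on total communication
cannot imply our results. Up to factors accounting for precision, Chebyshev iteration communicates
only $\mathcal O(d\kappa\log(1/\epsilon))$ bits, so such bounds say nothing once the memory exceeds
this amount.

Arjevani and Shamir \cite{AS15} proved lower bounds on the number of rounds in distributed
quadratic optimisation, under a structural assumption on the points that the machines can compute.
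Without that assumption, they treated a single round. Theorem \ref{thm:rounds} replaces the
assumption by a nearly quadratic budget of bits. Trade-offs between memory and oracle calls are
known for non-smooth convex problems \cite{MSSV22,Bla24}. For regression from independent Gaussian
samples, Sharan, Sidford and Valiant \cite{SSV19} conjectured that subquadratic memory forces a
polynomial dependence on the condition number. We prove a counterpart of this statement for
repeated passes in a worst-case order; we do not prove their conjecture. As far as we know, no
earlier lower bound for unrestricted algorithms with nearly quadratic memory shows that the number
of passes must grow polynomially with $\kappa$.

Several ingredients of the proof are borrowed. Disclosing one link of a chain at a time is the
strategy of Nisan and Wigderson for discrete pointer chasing \cite{NW93}. The extremal tridiagonal
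matrices and weights go back to Greenbaum \cite{Gre79} and Nemirovsky \cite{Nem92}. Assigning
alternate links to different machines appears in \cite{AS15}. The principle that a short message
says little about a random matrix in most directions is used in \cite{DKS19,MSSV22}, and the
separation into a small disclosed part and a well-spread remainder is in the spirit of
\cite{GPW17}. The new ingredient is the additive estimate in Lemma \ref{lem:link}.

\paragraph{Structure of the paper}
Section \ref{sec:background} defines the models and collects the known results that we use.
Section \ref{sec:results} states and discusses the lower bounds. Section \ref{sec:chain} analyses
chains of rotations, and Section \ref{sec:instance} converts them into least squares problems and
completes the proofs.

\paragraph{Notation}
For $W$ positive definite, $\|x\|_W^2=x^TWx$. The Frobenius norm is $\|\cdot\|_F$, the Loewner
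order is $\preceq$, and $P_K$ is the orthogonal projector onto a subspace $K$. Mutual information
and entropy, both in nats, are denoted by $\mathcal I(\cdot\,;\cdot)$ and $\mathcal H(\cdot)$. All
random variables take values in standard Borel spaces, all maps are measurable, and conditional
laws are regular versions.

\section{Technical background}\label{sec:background}

\subsection{Error measures and Chebyshev iteration}

For $a\in\{0,1\}$ and $x_*\ne0$, let
\begin{equation}\label{err}
 \err_a(x)=\frac{\|x-x_*\|_W}{\|x_*\|_W},\qquad W=(A^TA)^a .
\end{equation}
Thus $\err_0$ is the relative error in the solution, and
$\err_1(x)=\|A(x-x_*)\|_2/\|Ax_*\|_2$ is the quantity minimised by LSQR. With $T_p$ the Chebyshev
polynomial of degree $p$, define, for $\kappa>1$,
\begin{equation}\label{Ep}
 \mathcal E_p(\kappa)=\frac{1}{T_p\big(\frac{\kappa^2+1}{\kappa^2-1}\big)}
 =\frac{2\rho^p}{1+\rho^{2p}},\qquad \rho=\frac{\kappa-1}{\kappa+1}.
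\end{equation}
Chebyshev iteration for the normal equations \cite{GV61}, started at zero, stores
$\mathcal O(d)$ numbers and evaluates $A^T(b-Ax)$ once per step. This vector is a sum over the
rows, so each step takes one pass. The $p$th iterate satisfies
$\err_a\le\mathcal E_p(\kappa)$ for both values of $a$.

\subsection{Models of computation}

\begin{definition}[Multi-pass algorithm]\label{def:stream}
A \emph{$p$-pass algorithm with $M$ bits} is shown the rows of $(A\ \ b)$ in order, $p$ times. Its
state belongs to a set of at most $2^M$ elements. Each new state is an arbitrary function of the
old state, the current row, the position in the stream and a random string that is independent of
the input. The output $\hat x$ is a function of the final state and the random string.
\end{definition}

The random string is not charged to the memory, and the processing of a row may take unlimited
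time and workspace. We always assume $M\ge d$, that is, at least one bit per variable.

\begin{definition}[Protocol]\label{def:protocol}
Finitely many players hold inputs $Y_i$. A \emph{protocol} is a finite sequence of messages, with
the speakers fixed in advance. Each message takes finitely many values, is seen by all the players,
and is a function of its speaker's input and the earlier messages. The \emph{transcript} $\Pi$ is
the list of all messages. The protocol \emph{uses $C$ bits} if $\Pi$ takes at most $2^C$ values.
\end{definition}

In a \emph{$p$-round method}, the rows of $(A\ \ b)$ are divided between two machines, which share
a random string. In each round, both machines send a message that depends on their own rows, the
random string and the messages of earlier rounds. The output is a function of all the messages and
the random string. Chebyshev iteration performs one step per round.

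\subsection{Information and concentration}

The first lemma is the usual rectangle property of protocols.

\begin{lemma}\label{lem:rect}
Let $Y_1,\dots,Y_q$ be conditionally independent given $Z$, and let $Z^+$ be a function of
$(Z,Y_i)$ for a fixed $i$. Then $Y_1,\dots,Y_q$ are conditionally independent given $(Z,Z^+)$. For
$l\ne i$, the conditional law of $Y_l$ given $(Z,Z^+)$ equals its conditional law given $Z$.
\end{lemma}

\begin{proof}
Given $Z$, the pair $(Y_i,Z^+)$ and the variables $Y_l$, $l\neq i$, are mutually independent.
Conditioning further on $Z^+$ therefore changes only the law of $Y_i$.
\end{proof}

We use the chain rule and the data processing inequality for mutual information, and the following
case of the Donsker--Varadhan inequality.

\begin{lemma}[see \cite{PW25}]\label{lem:DV}
Let $\tilde U$ have the same law as $U$ and be independent of $Z$. For any bounded function
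$\Psi$,
\[
 \E\,\Psi(Z,U)\le \mathcal I(U;Z)+\log\E\, e^{\Psi(Z,\tilde U)} .
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 5.17]{Mec19}}]\label{lem:conc}
Let $R$ be Haar distributed on $SO(l)$, where $l\ge3$, and let $F:SO(l)\to\R$ be $\ell$-Lipschitz
with respect to the Frobenius norm. Then, for all $s>0$,
\[
 \P\big(F(R)\ge\E F(R)+s\big)\le\exp\left(-\frac{(l-2)s^2}{24\,\ell^2}\right).
\]
\end{lemma}

\section{Lower bounds for linear least squares}\label{sec:results}

Throughout, $c=5\cdot10^{-6}$; we have not tried to optimise this constant. In our main theorem,
$k$ controls the sparsity of the input, and $q$ trades the memory threshold against the sharpness
of the conclusion. The choice $q=p+1$ gives $t=p$, while $q=2$ gives $t=2p-1$.

\begin{theorem}[Passes]\label{thm:passes}
Let $\kappa>1$, $\delta\in(0,1)$ and $a\in\{0,1\}$. Suppose that the positive integers $d,k,p,q,M$
satisfy
\begin{equation}\label{cond:passes}
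 2pk\le d,\qquad 2\le q\le p+1,\qquad d\le M\le c\,\delta^2\,\frac{dk}{q\,p^2},
\end{equation}
and let $t=p-1+\lceil p/(q-1)\rceil$. There is a distribution of problems \eqref{LLS}, in which $A$
is $d\times d$, has its singular values in $[1,\kappa]$ and has at most $k+1$ non-zeros per row,
such that every $p$-pass algorithm with $M$ bits satisfies
\begin{equation}\label{concl}
 \P\big(\err_a(\hat x)\ge(1-\delta)\,\mathcal E_t(\kappa)\big)\ge1-\delta .
\end{equation}
\end{theorem}

\begin{theorem}[Rounds]\label{thm:rounds}
Let $\kappa,\delta,a$ be as above, and suppose that $2pk\le d$ and $d\le C\le c\,\delta^2dk/p$.
There is a distribution of problems of the same form, and a division of the rows between two
machines, such that every $p$-round method using $C$ bits satisfies \eqref{concl} with $t=p$.
\end{theorem}

Both theorems are proved in Section \ref{sec:instance}. In the distributions that we construct,
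$\|x_*\|_W$ is a constant that depends only on the parameters. We first record three consequences
for dense matrices.

\begin{corollary}[Minimax error]\label{cor:sharp}
If $d\le M\le (c/8)\,\delta^2d^2/p^4$, then every $p$-pass algorithm with $M$ bits has
$\err_a(\hat x)\ge(1-\delta)\mathcal E_p(\kappa)$, with probability at least $1-\delta$, on some
problem with singular values in $[1,\kappa]$.
\end{corollary}

\begin{proof}
The hypothesis implies $d\ge2p$. Apply Theorem \ref{thm:passes} with $q=p+1\le2p$ and
$k=\lfloor d/(2p)\rfloor\ge d/(4p)$.
\end{proof}

\begin{corollary}[Number of passes]\label{cor:passes}
Let $0<\epsilon\le1/2$ and $M\ge d$. Suppose that a $p$-pass algorithm with $M$ bits achieves
$\err_a(\hat x)\le\epsilon$, with probability at least $1/2$, on every $d\times d$ problem with
singular values in $[1,\kappa]$. Then
\begin{equation}\label{passbound}
 p\ge\min\left\{\frac{\kappa-1}{8}\log\frac1\epsilon,\
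 \left(\frac{c\,d^2}{128\,M}\right)^{1/3}\right\}.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $M\le cd^2/(128p^3)$. Then $d\ge 2p$, and \eqref{cond:passes} holds with
$\delta=1/4$, $q=2$ and $k=\lfloor d/(2p)\rfloor$. The event in \eqref{concl} must intersect the
event $\err_a(\hat x)\le\epsilon$, so
$\epsilon\ge\frac34\mathcal E_{2p-1}(\kappa)\ge\frac34\rho^{2p}$. The result follows from
$\log(1/\rho)\le2/(\kappa-1)$ and $\log(3/(4\epsilon))\ge\frac12\log(1/\epsilon)$.
\end{proof}

The next corollary concerns the guarantee that is usually required of a sketched solution.

\begin{corollary}[Approximating the optimal residual]\label{cor:residual}
Let $\gamma\ge1$ and $M\ge d$. Suppose that a $p$-pass algorithm with $M$ bits achieves
$\|A\hat x-b\|_2\le\gamma\|Ax_*-b\|_2$, with probability at least $1/2$, on every $(d+1)\times d$
problem with singular values in $[1,\kappa]$ and $\|Ax_*-b\|_2\ge\|b\|_2/(3\gamma)$. Then
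\eqref{passbound} holds with $\epsilon=1/2$.
\end{corollary}

\begin{proof}
Take the distribution used in the proof of Corollary \ref{cor:passes}, with $a=1$. Append a zero
row to $A$, with right-hand side equal to the constant $\beta=\|Ax_*\|_2/(2\gamma)$. The solution is
unchanged, the optimal residual is $\beta$, and $\|b\|_2=\beta\sqrt{4\gamma^2+1}\le3\gamma\beta$.
The assumed guarantee gives $\|A(\hat x-x_*)\|_2\le\gamma\beta$, that is, $\err_1(\hat x)\le1/2$.
The proof of Corollary \ref{cor:passes} now applies.
\end{proof}

\paragraph{Comparison with known algorithms}
The error in Corollary \ref{cor:sharp} is attained by Chebyshev iteration. At the other extreme,
$\mathcal O(d^2)$ numbers suffice to accumulate $A^TA$ and $A^Tb$ in one pass, so the exponent of
$d$ in the memory threshold cannot be raised. Likewise, a square matrix with $k+1$ non-zeros per
row can be stored in $\mathcal O(dk)$ numbers. Theorem \ref{thm:passes} with $q=p+1$ says that a
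$1/p^3$ fraction of this many bits, times a small constant, gives no worst-case benefit. Table
\ref{tab:summary} summarises the dense case.

\begin{table}[ht]
\centering
\caption{Upper and lower bounds for dense problems with singular values in $[1,\kappa]$.}
\label{tab:summary}
\begin{tabular}{|l|l|l|}
\hline
Method or result & Memory & Guarantee\\ \hline
Chebyshev iteration & $\mathcal O(d)$ numbers & error $\le\mathcal E_p(\kappa)$ after $p$ passes\\ \hline
Sketch and precondition & $\mathcal O(d^2)$ numbers & $\mathcal O(\log(1/\epsilon))$ passes\\ \hline
Corollary \ref{cor:sharp} & $o(d^2/p^4)$ bits & error $\ge(1-o(1))\mathcal E_p(\kappa)$ after $p$ passes\\ \hline
Corollary \ref{cor:passes} & $M$ bits & $\Omega(\min\{\kappa\log(1/\epsilon),(d^2/M)^{1/3}\})$ passes\\ \hline
\end{tabular}
\end{table}

\paragraph{The spectrum of the hard problems}
Our matrices have $t+1$ distinct singular values, each of high multiplicity. There is therefore no
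conflict with fast solvers for matrices that have only a few outlying singular values \cite{DS25}.

\paragraph{Precision of the input}
Real entries are only a convenience. Rounding acts on each row separately, so an algorithm for
rounded inputs is also an algorithm in the sense of Definition \ref{def:stream}. The singular
values and the solution depend continuously on the data, uniformly over our distributions. Hence
the bounds also hold for sufficiently finely rounded inputs, with arbitrarily small changes to
$\delta$ and to the interval $[1,\kappa]$.

\section{Following a vector through random rotations}\label{sec:chain}

A \emph{chain of width $k$ and length $t$} consists of independent \emph{pieces}
$y_0,U_1,\dots,U_t$, numbered $0,\dots,t$. Here $y_0$ is uniform on the unit sphere of $\R^k$ and
each $U_j$ is Haar distributed on $SO(k)$. We write
\[
 y_j=U_jy_{j-1},\qquad j=1,\dots,t .
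\]
Piece $j$ belongs to player $o(j)$, where $o(j)\ne o(j-1)$ for every $j\ge1$. The input $Y_i$ of
player $i$ consists of the pieces that belong to $i$ and an auxiliary random variable. The
auxiliary variables are independent of each other and of the chain.

\begin{definition}[Delayed protocol]
A protocol is \emph{delayed} if its messages can be divided into consecutive, possibly empty,
phases $0,\dots,t$ such that player $o(j)$ does not speak in phase $j$.
\end{definition}

In a delayed protocol, the obvious strategy announces $y_{j-1}$ in phase $j$, and so stops one link
short of $y_t$. The main result of this section is that every other strategy does too, unless it
reveals of order $k^2$ nats about the chain.

\begin{theorem}\label{thm:chain}
Let $k\ge8$, let $\Pi$ be the transcript of a delayed protocol, and let
$\mathcal J=\mathcal I(\Pi;y_0,U_1,\dots,U_t)$. For every unit vector $v$ that is a function of
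$\Pi$,
\begin{equation}\label{chainbound}
 \E\la v,y_t\ra^2\le 12288\,\frac{\mathcal J+t}{k^2}+\frac{16}{k}.
\end{equation}
\end{theorem}

The proof splits each $y_j$ into two orthogonal parts. One part lies in a publicly known subspace
and is conceded to the players. The other has no preferred direction. The next definition makes
this precise.

\begin{definition}[Covering subspace]\label{def:cover}
Let $y\in\R^k$ be a random unit vector. A subspace $K$ \emph{covers $y$ given $Z$} if $K$ is a
function of $Z$ and, almost surely,
\begin{equation}\label{cover}
 \dim K\le\frac k2\qquad\text{and}\qquad
 \E\big[P_{K^\perp}yy^TP_{K^\perp}\,\big|\,Z\big]\preceq\frac8k\,I .
\end{equation}
\end{definition}

The following lemma shows that this property passes through one link with the same constant $8$,
and that the conceded mass increases only by an additive term.

\begin{lemma}[One link]\label{lem:link}
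Let $k\ge8$ and let $U$ be Haar distributed on $SO(k)$. Suppose that the unit vector $y$ is
conditionally independent of $U$ given $Z$, and that $K$ covers $y$ given $Z$. Let
$Z'=(Z,UP_K,y)$. Then there is a subspace $K'$ that covers $Uy$ given $Z'$ and satisfies
\begin{equation}\label{link}
 \E\|P_{K'}Uy\|_2^2\le\E\|P_Ky\|_2^2+6144\,\frac{\mathcal I(U;Z)+1}{k^2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction of $K'$.} Write $Uy=u+r$, where
\[
 u=UP_Ky,\qquad r=UP_{K^\perp}y .
\]
The vector $u$ and the subspace $UK$ are functions of $Z'$, and $r$ is orthogonal to $UK$. Let
$\Sigma=\E[rr^T\,|\,Z']$, and let $Q$ be the orthogonal projector onto the span of the eigenvectors
of $\Sigma$ whose eigenvalues exceed $8/k$. The range of $\Sigma$ is orthogonal to $UK$, so $Qu=0$.
Moreover,
\begin{equation}\label{rankQ}
 \frac8k\rank Q\le\tr(Q\Sigma)=\E\big[\|Qr\|_2^2\,\big|\,Z'\big]\le1 .
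\end{equation}
Let $K'$ be the span of $u$ and the range of $Q$. Then $\dim K'\le1+k/8\le k/2$. Since $u$ is
orthogonal to both $r$ and the range of $Q$,
\[
 P_{K'}Uy=u+Qr,\qquad P_{K'^\perp}Uy=(I-Q)r .
\]
As $(I-Q)\Sigma(I-Q)\preceq(8/k)I$, the subspace $K'$ covers $Uy$ given $Z'$. Orthogonality also
gives
\begin{equation}\label{pyth}
 \E\|P_{K'}Uy\|_2^2=\E\|P_Ky\|_2^2+w,\qquad\text{where } w=\E\|Qr\|_2^2 .
\end{equation}
It remains to bound $w$.

\emph{Reduction to a function of the rotation.} Regard $Q$ as a projector-valued function
$Q(z,VP_K,\eta)$ of the three components of $Z'$, extended by zero wherever it is undefined. Fix a
value $z$ of $Z$ for which \eqref{cover} holds. Write $K=K(z)$, and let $\mu_z$ be the conditional
law of $y$. For $V\in SO(k)$, define
\begin{align*}
 F(z,V)&=\left(\int\big\|Q(z,VP_K,\eta)\,VP_{K^\perp}\eta\big\|_2^2\,d\mu_z(\eta)\right)^{1/2},\\
 G(z,V)&=\left(\frac2k\int\rank Q(z,VP_K,\eta)\,d\mu_z(\eta)\right)^{1/2},\\
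 \Delta(z,V)&=\max\{F(z,V)-G(z,V),\,0\}.
\end{align*}
By conditional independence, the law of $y$ given $(Z,U)$ is $\mu_Z$. Hence $\E F(Z,U)^2=w$, and
\eqref{rankQ} gives
\[
 \E\, G(Z,U)^2=\frac2k\,\E\rank Q\le\frac w4 .
\]
From $F^2\le2G^2+2\Delta^2$ we obtain $w\le w/2+2\,\E\Delta(Z,U)^2$, that is,
\begin{equation}\label{wDelta}
 w\le4\,\E\,\Delta(Z,U)^2 .
\end{equation}

\emph{Concentration under Haar measure.} Fix $z$ and $V$, and let $l=k-\dim K\ge k/2\geq 4$. Let $R$
be Haar distributed on the group of rotations that fix $K$ pointwise, which is isometric to
$SO(l)$. Since $VRP_K=VP_K$, replacing $V$ by $VR$ changes neither the projectors $Q$ nor the value
of $G$. The vector $RP_{K^\perp}\eta$ is uniform on a sphere in $K^\perp$ of radius at most one.
Therefore
\[
 \E_R\big\|Q\,VRP_{K^\perp}\eta\big\|_2^2\le\frac{\rank Q}{l}\le\frac2k\rank Q,
\]
and Jensen's inequality gives $\E_RF(z,VR)\le G(z,V)$.

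For two rotations $R,R'$ in this group, the triangle inequality in $L^2(\mu_z)$ and \eqref{cover}
give
\[
 |F(z,VR)-F(z,VR')|\le\left(\int\|(R-R')P_{K^\perp}\eta\|_2^2\,d\mu_z(\eta)\right)^{1/2}
 \le\sqrt{\frac8k}\,\|R-R'\|_F .
\]
Lemma \ref{lem:conc}, with $\ell^2=8/k$ and $l-2\ge k/4$, now yields
\[
 \P_R\big(\Delta(z,VR)\ge s\big)\le\exp(-k^2s^2/768)\qquad\text{for all } s>0 .
\]
Let $\Psi=k^2\Delta^2/1536$. Then $\P_R(e^{\Psi(z,VR)}\ge\tau)\le\tau^{-2}$ for $\tau>1$, so
$\E_R\,e^{\Psi(z,VR)}\le2$. If $\tilde U$ is Haar distributed on $SO(k)$ and independent of $R$,
then $\tilde UR$ is also Haar distributed. Hence $\E\,e^{\Psi(z,\tilde U)}\le2$ for almost every
$z$.

\emph{Change of measure.} The function $\Psi$ is bounded, so Lemma \ref{lem:DV} gives
\[
 \E\,\Delta(Z,U)^2\le\frac{1536}{k^2}\big(\mathcal I(U;Z)+\log2\big).
\]
Combining this with \eqref{pyth} and \eqref{wDelta} proves \eqref{link}.
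\end{proof}

We now apply the lemma once for each link.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
For the purpose of the analysis, we insert additional announcements between the phases. They do not
alter the original messages. We define records $Z_0,\dots,Z_t$ and subspaces $K_0,\dots,K_t$ such
that $K_j$ covers $y_j$ given $Z_j$.

Let $Z_0$ consist of the messages of phase $0$, and let $K_0=\{0\}$. Player $o(0)$ is silent in
this phase. By Lemma \ref{lem:rect}, $y_0$ is uniform given $Z_0$, so $K_0$ covers $y_0$ given
$Z_0$.

Let $1\le j\le t$, and suppose that $Z_{j-1}$ and $K_{j-1}$ have been defined. The record $Z_j$ is
obtained by appending to $Z_{j-1}$, in this order:
\begin{itemize}
\item[(i)] the matrix $U_jP_{K_{j-1}}$, announced by player $o(j)$;
\item[(ii)] the whole of piece $j-1$, announced by player $o(j-1)$;
\item[(iii)] the messages of phase $j$.
\end{itemize}
Each item is a function of the preceding record and one player's input. By Lemma \ref{lem:rect},
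the inputs are conditionally independent given each record.

The vector $y_{j-1}$ is a function of $Z_{j-1}$ and the input of player $o(j-1)$, while $U_j$
belongs to the different player $o(j)$. Hence $y_{j-1}$ and $U_j$ are conditionally independent
given $Z_{j-1}$. Lemma \ref{lem:link} provides a subspace $K_j$ that covers $y_j$ given
$Z_j'=(Z_{j-1},U_jP_{K_{j-1}},y_{j-1})$, with
\begin{equation}\label{recursion}
 \E\|P_{K_j}y_j\|_2^2\le\E\|P_{K_{j-1}}y_{j-1}\|_2^2
 +6144\,\frac{\mathcal I(U_j;Z_{j-1})+1}{k^2}.
\end{equation}
Player $o(j)$ takes no part in (ii) or (iii). By Lemma \ref{lem:rect}, the law of $U_j$ given $Z_j$
is therefore its law given $(Z_{j-1},U_jP_{K_{j-1}})$. Since $Z_j'$ is a function of $Z_j$, it
follows that $y_j=U_jy_{j-1}$ has the same conditional law given $Z_j$ as given $Z_j'$. Thus $K_j$
covers $y_j$ given $Z_j$, which completes the construction.

We next sum the information terms. By induction, $Z_{j-1}$ is a function of
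$(\Pi,y_0,U_1,\dots,U_{j-1})$. Data processing and the independence of the pieces give
\[
 \mathcal I(U_j;Z_{j-1})\le\mathcal I(U_j;\Pi,y_0,U_1,\dots,U_{j-1})
 =\mathcal I(U_j;\Pi\,|\,y_0,U_1,\dots,U_{j-1}).
\]
By the chain rule, the sum of the right-hand sides over $j$ is at most $\mathcal J$. Hence
\eqref{recursion} gives $\E\|P_{K_t}y_t\|_2^2\le6144(\mathcal J+t)/k^2$.

Finally, $v$ is a function of $Z_t$, so \eqref{cover} implies
\[
 \E\la v,y_t\ra^2\le2\,\E\|P_{K_t}y_t\|_2^2+2\,\E\la v,P_{K_t^\perp}y_t\ra^2
 \le12288\,\frac{\mathcal J+t}{k^2}+\frac{16}k . \qedhere
\]
\end{proof}

\section{From chains to least squares problems}\label{sec:instance}

\subsection{An extremal bidiagonal system}

Let $t\ge1$ and $0<\lambda_0<\dots<\lambda_t$. The following quantities will be needed:
\begin{equation}\label{Lambda}
 \ell_i=\prod_{j\ne i}\frac{\lambda_j}{\lambda_j-\lambda_i},\qquad
 \Lambda=\sum_{i=0}^t|\ell_i| .
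\end{equation}
The number $\ell_i$ has sign $(-1)^i$. By Lagrange interpolation,
\begin{equation}\label{lagrange}
 \psi(0)=\sum_{i=0}^t\ell_i\,\psi(\lambda_i)
\end{equation}
for every polynomial $\psi$ of degree at most $t$. The next two lemmas are a form of the classical
worst-case construction for Krylov methods \cite{Gre79,Nem92}. We include their short proofs.
Vectors in $\R^{t+1}$ are indexed by $0,\dots,t$, and $e_0$ is the first coordinate vector.

\begin{lemma}\label{lem:nodes}
For $\lambda_i=\frac{\kappa^2+1}2-\frac{\kappa^2-1}2\cos(i\pi/t)$, all the $\lambda_i$ lie in
$[1,\kappa^2]$ and $1/\Lambda=\mathcal E_t(\kappa)$.
\end{lemma}

\begin{proof}
The polynomial $\psi(\lambda)=T_t\big((\kappa^2+1-2\lambda)/(\kappa^2-1)\big)$ satisfies
$\psi(\lambda_i)=(-1)^i$. By \eqref{lagrange}, $\psi(0)=\Lambda$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $a\in\{0,1\}$. There are a lower bidiagonal matrix $L\in\R^{(t+1)\times(t+1)}$, with singular
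values $\sqrt{\lambda_0},\dots,\sqrt{\lambda_t}$, and a scalar $\beta$ with the following property.
With $B=L^TL$ and $z=\beta L^{-1}e_0$, we have $\|z\|_{B^a}=1$, $z_t\ne0$ and
\begin{equation}\label{lastcoord}
 \|f\|_{B^a}^2\ge\frac{f_t^2}{\Lambda^2z_t^2}\qquad\text{for all } f\in\R^{t+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $w_i=|\ell_i|/\Lambda$, $D=\diag(\lambda_i)$, $\xi_i=(w_i\lambda_i^{-a})^{1/2}$ and $g=D\xi$.
The $\lambda_i$ are distinct and $g$ has no zero entry, so $g,Dg,\dots,D^tg$ are linearly
independent. Let $O$ be the orthogonal matrix obtained from these vectors by the Gram--Schmidt
process. Then $B=O^TDO$ is tridiagonal and positive definite, and $O^Tg=\|g\|_2e_0$.

A Cholesky factorisation that starts from the last index gives $B=L^TL$, with $L$ lower bidiagonal.
Set $\beta=\|g\|_2/L_{00}$. Since $L^Te_0=L_{00}e_0$, we have $Bz=\|g\|_2e_0$. Hence $z=O^T\xi$ and
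$\|z\|_{B^a}^2=\sum_iw_i=1$.

If $u_t=0$, then $Ou$ lies in the span of $g,\dots,D^{t-1}g$. Thus $z-u=O^T\psi(D)\xi$ for a
polynomial $\psi$ of degree at most $t$ with $\psi(0)=1$. By the Cauchy--Schwarz inequality and
\eqref{lagrange},
\[
 \|z-u\|_{B^a}^2=\sum_iw_i\psi(\lambda_i)^2\ge\Big(\sum_iw_i|\psi(\lambda_i)|\Big)^2
 \ge\frac1{\Lambda^2}.
\]
This excludes $u=z$, so $z_t\ne0$. For $f_t\ne0$, the choice $u=z-(z_t/f_t)f$ gives
\eqref{lastcoord}. For $f_t=0$, there is nothing to prove.
\end{proof}

\subsection{The hard distribution}

Take $L$, $\beta$ and $z$ from Lemma \ref{lem:scalar}. To a chain of width $k$ and length $t$ we
associate the following square system in the unknowns $x_0,\dots,x_t\in\R^k$:
\begin{equation}\label{block}
 L_{00}\,x_0=\beta y_0,\qquad L_{j,j-1}\,U_jx_{j-1}+L_{jj}\,x_j=0\quad(j=1,\dots,t).
\end{equation}
The $j$th group of equations depends only on piece $j$, and each equation involves at most $k+1$
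unknowns.

\begin{lemma}\label{lem:block}
Let $A_0$ be the matrix of \eqref{block}, $x_*$ its solution and $W_0=(A_0^TA_0)^a$. The singular
values of $A_0$ are the $\sqrt{\lambda_i}$, and $\|x_*\|_{W_0}=1$. For any
$x=(x_0,\dots,x_t)$ and any unit vector $v$ such that $x_t$ is a multiple of $v$,
\[
 \|x-x_*\|_{W_0}^2\ge\frac{1-\la v,y_t\ra^2}{\Lambda^2}.
\]
\end{lemma}

\begin{proof}
The block diagonal matrix $\Gamma=\diag(I,\,U_1,\,U_2U_1,\,\dots,\,U_t\cdots U_1)$ is orthogonal,
and
\[
 A_0=\Gamma(L\otimes I)\Gamma^T,\qquad W_0=\Gamma(B^a\otimes I)\Gamma^T,\qquad
 x_*=\Gamma(z\otimes y_0).
\]
This gives the first two claims, and shows that the last block of $x_*$ is $z_ty_t$.

Regard $\Gamma^T(x-x_*)$ as $k$ vectors in $\R^{t+1}$, one for each coordinate of $\R^k$. Applying
\eqref{lastcoord} to each of them and summing, we obtain
\[
 \|x-x_*\|_{W_0}^2\ge\frac{\|x_t-z_ty_t\|_2^2}{\Lambda^2z_t^2}.
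\]
The squared distance from $z_ty_t$ to the line spanned by $v$ is $z_t^2(1-\la v,y_t\ra^2)$.
\end{proof}

\begin{definition}[Hard distribution]\label{def:hard}
Let $(t+1)k\le d$ and $h=\lfloor d/((t+1)k)\rfloor$. Draw $h$ independent chains of width $k$ and
length $t$, and form the system \eqref{block} for each of them, on disjoint sets of variables. For
each remaining variable $\chi$, add the equation $\sqrt{\lambda_0}\,\chi=0$. Player $o(j)$ receives
the $j$th group of equations of every chain, and player $o(0)$ also receives the added equations.
\end{definition}

By Lemma \ref{lem:block}, the resulting matrix is $d\times d$, its singular values are the
$\sqrt{\lambda_i}$, and $\|x_*\|_W^2=h$.

\begin{theorem}\label{thm:protocol}
Let $\delta\in(0,1)$, and suppose that $(t+1)k\le d$ and
\begin{equation}\label{cond:protocol}
 d\le C\le2c\,\delta^2\,\frac{dk}{t+1}.
\end{equation}
Let $\hat x$ be a function of the transcript of a delayed protocol that uses $C$ bits. Under the
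distribution of Definition \ref{def:hard},
\[
 \P\big(\err_a(\hat x)\ge(1-\delta)/\Lambda\big)\ge1-\delta .
\]
\end{theorem}

\begin{proof}
Let $\theta=(t+1)C/(dk)$, so that $\theta\le10^{-5}\delta^2$. Since $C\ge d$, we have
$(t+1)/k\le\theta$. In particular, $k\ge8$.

For $i=1,\dots,h$, let $X^{(i)}$ denote the $i$th chain and $y_t^{(i)}$ its last vector. Let
$v^{(i)}$ be the normalised block of $\hat x$ that corresponds to the unknown $x_t$ of this chain,
or a fixed unit vector if that block is zero. The chains are independent, so the chain rule gives
\[
 \sum_{i=1}^h\mathcal I(\Pi;X^{(i)})\le\mathcal I(\Pi;X^{(1)},\dots,X^{(h)})
 \le\mathcal H(\Pi)\le C .
\]
We apply Theorem \ref{thm:chain} to each chain in turn, taking each player's pieces of the other
chains as that player's auxiliary variable. Using $h\ge d/(2(t+1)k)$, we find that the average
$\sigma=\frac1h\sum_i\la v^{(i)},y_t^{(i)}\ra^2$ satisfies
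\[
 \E\,\sigma\le12288\left(\frac{C}{hk^2}+\frac t{k^2}\right)+\frac{16}k
 \le12288\,(2\theta+\theta)+16\,\theta\le\delta^2 .
\]
By Markov's inequality, $\sigma\le\delta$ with probability at least $1-\delta$. On this event,
summing Lemma \ref{lem:block} over the chains gives
\[
 \err_a(\hat x)^2\ge\frac{1-\sigma}{\Lambda^2}\ge\frac{(1-\delta)^2}{\Lambda^2}. \qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

In both proofs we use Definition \ref{def:hard} with the nodes of Lemma \ref{lem:nodes}, so that
$1/\Lambda=\mathcal E_t(\kappa)$. This distribution does not depend on the algorithm. We may
therefore fix the algorithm's random string and average over it at the end. It remains to show that
the algorithm gives a delayed protocol.

\begin{proof}[Proof of Theorem \ref{thm:passes}]
Take players $0,\dots,q-1$ and let $o(j)=j\bmod q$. Order the rows so that those of player $q-1$
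come first, then those of player $q-2$, and so on down to player $0$. In each pass, each player runs
the algorithm on that player's own rows and announces the resulting state. This is a protocol with
$pq$ messages, which uses $C=pqM$ bits and determines $\hat x$.

The $i$th message is sent by player $-i\bmod q$. Let phase $j$ consist of those messages with
numbers $i=(q-1)j+l$, $1\le l\le q-1$, that exist. Their senders are congruent to $j-l$ modulo $q$,
so none of them is $o(j)$. Phases $0,\dots,t$ contain all the messages, because
\[
 (q-1)(t+1)=(q-1)\left(p+\left\lceil\frac p{q-1}\right\rceil\right)\ge pq .
\]
Hence the protocol is delayed. Since $t+1\le2p$, condition \eqref{cond:passes} implies
$(t+1)k\le d$ and \eqref{cond:protocol}. Theorem \ref{thm:protocol} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rounds}]
Let $t=p$ and $o(j)=j\bmod2$. For $j=0,\dots,p$, let phase $j$ consist of the messages that machine
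$(j+1)\bmod2$ sends in rounds $j$ and $j+1$, omitting rounds outside $\{1,\dots,p\}$.

Every message occurs in exactly one phase. The messages of phase $j$ depend only on the sender's
rows, its earlier messages, and the other machine's messages from rounds up to $j$. The latter all
occur in earlier phases. Thus the phases define a protocol, and machine $o(j)$ is silent in phase
$j$. Since $p+1\le2p$, the hypotheses of Theorem \ref{thm:protocol} hold, and the result follows.
\end{proof}

\paragraph{Other sets of singular values}
Theorem \ref{thm:protocol} holds for arbitrary nodes. Let $\Omega\subset(0,\infty)$ be compact, with
at least $t+1$ points. By the equioscillation theorem, the polynomial of degree at most $t$ with
$\psi(0)=1$ that is smallest on $\Omega$ alternates at $t+1$ points of $\Omega$. For these nodes,
\eqref{lagrange} gives
\[
 \frac1\Lambda=\min_{\deg\psi\le t,\ \psi(0)=1}\ \max_{\lambda\in\Omega}|\psi(\lambda)| .
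\]
Theorems \ref{thm:passes} and \ref{thm:rounds} therefore hold for the class of problems in which
the spectrum of $A^TA$ lies in $\Omega$, with this quantity in place of $\mathcal E_t(\kappa)$. On
every such class, the best polynomial method is minimax optimal below the memory threshold.

\section{Conclusion and future directions}

We have determined the worst-case error of least squares solvers that make $p$ passes over the data
with $o(d^2/p^4)$ bits of memory: up to a factor $1-o(1)$, it is the error of Chebyshev iteration.
The large preconditioner stored by sketching solvers is thus not an artefact of how they are built.
Any method whose number of passes is polylogarithmic in $d$ on all polynomially conditioned problems
needs $d^2/\mathrm{polylog}(d)$ bits.

Two questions remain open. First, we do not know the correct power of $p$ in the memory threshold.
Corollary \ref{cor:passes} gives at most $d^{1/3}$ passes for nearly linear memory, and we expect
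the true order to be $\min\{\kappa\log(1/\epsilon),d^2/M\}$, up to logarithmic factors. Proving this
would seem to require problems that reuse one rotation of order $d$, in place of $t$ rotations of
order $d/t$. Second, our argument depends on the order of the rows, through the conditional
independence in Lemma \ref{lem:rect}. That independence is lost when the rows are sampled afresh at
each step, so the conjecture of \cite{SSV19} for independent samples needs a further idea.

\end{document}
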